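\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newcommand{\p}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wh}{\widehat}
\newcommand{\ol}{\overline}
\newcommand{\src}{v_{\star}}
\newcommand{\Cl}{\mathsf{C}}
\DeclareMathOperator{\err}{err}
\DeclareMathOperator{\dist}{dist}
\def\cA{{\mathcal A}}
\def\cB{{\mathcal B}}
\def\cE{{\mathcal E}}
\def\cF{{\mathcal F}}
\def\cG{{\mathcal G}}
\def\cI{{\mathcal I}}
\def\cN{{\mathcal N}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{Finding the source of invasion percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}
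\maketitle

\begin{abstract}
We study whether the starting point of invasion percolation can be recovered from a single snapshot of the invaded set. Neither the weights nor the order of invasion are observed.

On the triangular lattice we show that it can, and we determine the optimal rate. The smallest number of guesses that captures the source with probability $1-\eps$ stays bounded as the size $n$ of the cluster grows, and it equals $\eps^{-91/5+o(1)}$. The estimator compares volume with perimeter in balls of many radii and runs in polynomial time. On regular trees we show that it cannot: for every $\delta>0$, any rule that makes $n^{3/4-\delta}$ guesses misses the source with probability going to $1$. This is the reverse of what happens for simple random walk, whose source can be located on regular trees and cannot be located in the plane.
\end{abstract}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
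\section{Introduction} \label{sec:intro}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

A spreading process is often noticed only long after it began, when all that can be seen is the region that it has reached. Finding where it started is a basic inference problem, whether the region was covered by a rumor, an epidemic, or a fluid. The rigorous theory of this problem is concerned mostly with trees. There the branches leaving the source never meet again, so their sizes keep a record of the early history. Lattices offer no such record, and much less is known about them. Here we solve the problem for \emph{invasion percolation}~\cite{CKLW82,WW83} on the triangular lattice and on regular trees. Invasion percolation is the standard model for the slow displacement of one fluid by another in a porous medium, and it is a basic example of self-organized criticality.

The model is defined as follows. Let $G$ be an infinite, connected, locally finite, vertex-transitive graph, and give its vertices i.i.d.\ weights $U_x$, uniform on $[0,1]$. For a set $A$ of vertices, let $\partial A$ be the set of vertices outside $A$ that have a neighbor in $A$. Fix a vertex $\src$, the \emph{source}.
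\begin{itemize}
\item At time $1$ the invaded set is $I_1=\{x_1\}$, where $x_1=\src$.
\item Given $I_n$, let $x_{n+1}$ be the vertex of $\partial I_n$ with the smallest weight, and let $I_{n+1}=I_n\cup\{x_{n+1}\}$.
\end{itemize}
We write $I_\infty:=\bigcup_n I_n$. The process has no parameter, yet the cluster that it builds resembles a critical percolation cluster. This resemblance makes the source hard to find, because in a critical percolation cluster of a given shape every vertex is equally likely to be the origin.

\subsection{Questions: point estimates and confidence sets} \label{sec:questions}

We observe only the set $I_n$. A \emph{rule with $K$ guesses} is a possibly randomized map $H$ that assigns to each finite set of vertices a set of at most $K$ vertices. To express that the source is unknown, we require that $H(\varphi A)$ and $\varphi H(A)$ have the same law for every automorphism $\varphi$ of $G$. An \emph{estimator} is a rule that makes exactly one guess.

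\textbf{Point estimates.} Is there an estimator whose distance from the source remains tight as $n\to\infty$? If so, how light can the tail of this distance be?

\textbf{Confidence sets.} How many guesses are needed to capture the source with probability close to~$1$? In the spirit of~\cite{BDL17}, define
\[
\err_n(K):=\inf_H \p\left(\src\notin H(I_n)\right),
\qquad
K(\eps):=\inf\Big\{K:\limsup_{n\to\infty}\err_n(K)\le\eps\Big\},
\]
where the first infimum is over all rules with $K$ guesses. Is $K(\eps)$ finite, and how does it grow as $\eps\to0$?

\subsection{Summary of results and methods} \label{sec:results}

The answers depend on the graph.
\begin{itemize}
\item \textbf{In the plane the source can be found.} On the triangular lattice we determine the optimal exponents for both point estimates and confidence sets.
\item \textbf{On regular trees the source cannot be found.} Here $K(\eps)=\infty$ for every $\eps<1$, and even $n^{3/4-\delta}$ guesses do not suffice.
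\end{itemize}

\subsubsection{Finding the source in the plane}

We embed the triangular lattice in the plane with edges of unit length and write $|\cdot|$ for the Euclidean norm.

\begin{theorem}[Locating the source within bounded distance]\label{thm:point}
Consider invasion percolation on the triangular lattice and fix $\delta\in(0,1/100)$. There are an estimator $\wh v_n=\wh v(I_n)$, computable in time polynomial in $n$, and a finite constant $C=C(\delta)$, such that for all $R\ge1$,
\[
\limsup_{n\to\infty}\p\left(|\wh v_n-\src|>R\right)\le C R^{-5/48+2\delta}.
\]
\end{theorem}

The invaded vertices nearest to $\wh v_n$ form a natural confidence set. Our second result shows that, at the level of exponents, neither this set nor the estimator can be improved.

\begin{theorem}[The optimal number of guesses]\label{thm:set}
On the triangular lattice, both $\liminf_{n}\err_n(K)$ and $\limsup_{n}\err_n(K)$ are equal to $K^{-5/91+o(1)}$ as $K\to\infty$. Consequently,
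\[
K(\eps)=\eps^{-91/5+o(1)}\qquad\text{as }\eps\to0.
\]
Moreover, every estimator satisfies $\liminf_{n}\p(|\wh v_n-\src|>R)\ge R^{-5/48-o(1)}$ as $R\to\infty$.
\end{theorem}

The exponents $5/48$ and $5/91$ are those of the tails of the radius and the volume of a critical percolation cluster. The source cannot be told apart from the other vertices of its own critical cluster, and the theorems say that, up to subpolynomial factors, nothing else hides it. We now describe the proof of the upper bounds.

\textbf{Volume minus perimeter.} Let $B(v,r)$ be the set of vertices within distance $r$ of $v$. For $1\le n\le\infty$, the \emph{surplus} of this ball is
\begin{equation}\label{eq:surplus}
S_n(v,r):=|I_n\cap B(v,r)|-|\partial I_n\cap B(v,r)|.
\end{equation}
The weights that the invasion examines in the ball are i.i.d. If it examines $N$ of them and accepts those below a level $p$, then the surplus is $(2p-1)N$, up to fluctuations of order $\sqrt N=O(r)$. So the surplus measures the level at which a region was invaded.

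\textbf{The imprint of the early steps.} To escape from $B(\src,r)$, the invasion typically has to accept weights as large as $1/2+r^{-3/4}$, by which time it has examined about $r^{91/48}$ vertices. This leaves a surplus of about $r^{55/48}$, which later growth does not erase. Since $55/48>1$, it stands out from the fluctuations. A ball whose distance from the source is much larger than its radius is invaded at a lower level, and its surplus is smaller.

\textbf{Using many scales.} A single radius is not enough, since a large cluster contains every local pattern somewhere. On the other hand, demanding a large surplus at \emph{every} radius would reject the true source too often to give the right exponent. We ask instead for one good radius in each window $[t^{\delta},t]$. A good radius arises whenever an open circuit around the source is closely followed by a closed one. If this never happens in a window, then each scale in the window contributes a one-arm event, and these events together cost about $t^{-5/48}$.

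\subsubsection{The source cannot be found on regular trees}

\begin{theorem}[Impossibility on regular trees]\label{thm:tree}
Consider invasion percolation on the regular tree of degree $d\ge3$. For every $\delta>0$,
\[
\lim_{n\to\infty}\err_n\big(n^{3/4-\delta}\big)=1.
\]
\end{theorem}

The early steps leave an imprint on trees as well, but it is too faint. We compare the invasion with a critical branching process, in which the source cannot be singled out. The likelihood ratio between the two is typically $n^{1/4+o(1)}$, while there are $n^{1-o(1)}$ candidates to choose from.

\subsection{Related work} \label{sec:related}

We are not aware of an earlier result, positive or negative, on locating the source of invasion percolation. The question connects two lines of work.

\paragraph{Locating the source of a growth process.} Shah and Zaman~\cite{SZ11} studied source detection for the susceptible-infected (Eden) process on trees, and Khim and Loh~\cite{KL17} obtained confidence sets of bounded size on regular trees. Bubeck, Devroye, and Lugosi~\cite{BDL17} showed that $K(\eps)$ is finite for uniform and preferential attachment trees. Its growth in these two models was later determined in~\cite{AFKLT24} and~\cite{CCLLR24}, respectively. Closest to our setting is the work of Goenka, Keevash, and Przyby{\l}owski~\cite{GKP26}. They formulate the problem for growth processes on general graphs, including lattices, and study it for simple random walk. They prove that its source can be located with positive probability on strongly transient transitive graphs, and that it cannot be located on recurrent ones.

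\paragraph{Invasion percolation and critical percolation.} Chayes, Chayes, and Newman~\cite{CCN85} proved that the surface-to-volume ratio of the invaded set converges to its critical value. Their method, which is to view the examined weights as an i.i.d.\ sequence, is behind our Lemma~\ref{lem:sampling}. Our estimator uses the local correction to their law. Comparing a near-critical bias with square-root fluctuations is also how Nolin and Werner~\cite{NW09} distinguish near-critical from critical interfaces. The volume growth of the planar cluster was found by Zhang~\cite{Zha95} and J\'arai~\cite{Jar03}, and the size of its first pond by van den Berg, J\'arai, and V\'agv\"olgyi~\cite{BJV07}.

The invasion cluster is known to be singular with respect to the incipient infinite cluster. This was shown on trees by Angel, Goodman, den Hollander, and Slade~\cite{AGHS08}, and in the plane by Damron, Sapozhnikov, and V\'agv\"olgyi~\cite{DSV09}. In those results the location of the source is known. Theorems~\ref{thm:set} and~\ref{thm:tree} show that singularity does not decide whether an unknown source can be found. Our proof on trees uses the backbone decomposition of~\cite{AGHS08}. The growth rates of ponds that we need are due to Goodman~\cite{Goo12}, and we include their short derivation.

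\subsection{Discussion and open problems} \label{sec:discussion}

\begin{itemize}
\item \textbf{Other lattices.} We work on the triangular lattice in order to use its critical exponents, and we do not treat other planar lattices. We also do not know what happens on $\Z^d$ for $d\ge3$. It is natural to guess that the source can be found below the upper critical dimension $6$ and cannot be found above it.
\item \textbf{The exponent on trees.} Our likelihood ratio is computed as if the levels of the ponds were observed, so $3/4$ need not be the right exponent. What is the right one?
\item \textbf{Finer asymptotics.} How does $\err_n(K)$ compare, beyond the exponent, with the probability that a critical cluster has at least $K$ vertices?
\item \textbf{Less information.} The surplus depends on how $I_n$ sits in the lattice. Can the source be found from the abstract graph induced by $I_n$?
\end{itemize}

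\subsection{Outline} \label{sec:outline}

In Section~\ref{sec:point} we define the estimator and prove Theorem~\ref{thm:point}. In Section~\ref{sec:set} we prove the matching lower bound and deduce Theorem~\ref{thm:set}. Section~\ref{sec:tree}, which can be read independently, contains the proof of Theorem~\ref{thm:tree}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Locating the source in the plane} \label{sec:point}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

In this section and the next, $G$ is the triangular lattice, $\src=0$, and $\delta\in(0,1/100)$ is fixed. The letters $c$ and $C$ denote positive finite constants that may change from line to line. They depend only on $\delta$.

\begin{definition}[The estimator]\label{def:estimator}
For an integer $r\ge1$, say that $v$ \emph{raises an alarm at radius $r$} (at time $n\le\infty$) if
\[
S_n(v,r)\ge r^{55/48-\delta}.
\]
Let $t_n:=n^{1/20}$. Let $\rho_n(v)$ be the smallest positive integer $\rho$ such that, for every integer $t\in[\rho,t_n]$, the vertex $v$ raises an alarm at time $n$ at some radius in $[t^\delta,t]$. The estimator $\wh v_n$ is a uniformly chosen minimizer of $\rho_n$ over $I_n$.
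\end{definition}

The condition on $\rho$ is empty when $\rho>t_n$, so $\rho_n(v)$ is well defined. The estimator respects the symmetries of the lattice and is computable in polynomial time.

After some preliminaries in Section~\ref{sec:prelim}, we show in Section~\ref{sec:far} that distant vertices do not raise alarms, and in Section~\ref{sec:near} that the source does. We prove Theorem~\ref{thm:point} in Section~\ref{sec:together}. The proofs of three percolation estimates are deferred to Section~\ref{sec:remaining}.

\subsection{Preliminaries} \label{sec:prelim}

A vertex $x$ is \emph{$p$-open} if $U_x\le p$ and \emph{$p$-closed} otherwise. We omit $p$ when it takes the critical value $1/2$. Let $A(v;a,b):=B(v,b)\setminus B(v,a)$, and write $B(r)$ and $A(a,b)$ when the center is $0$. A \emph{circuit} of $A(v;a,b)$ is a cycle in this annulus that surrounds $B(v,a)$. A \emph{crossing} is a path in the annulus from a neighbor of $B(v,a)$ to a neighbor of the complement of $B(v,b)$. By planar duality, an annulus has a $p$-closed circuit if and only if it has no $p$-open crossing, and the same holds with the two states exchanged.

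Let $\pi_p(a,b)$ be the probability that $A(a,b)$ has a $p$-open crossing. Put $\pi_p(b):=\pi_p(0,b)$ for $b\ge2$, $\pi_p(b):=1$ for $b<2$, and $\pi:=\pi_{1/2}$. Besides the Harris inequality, we use the following classical facts; see~\cite{Nol08} and the summary in~\cite[Section~2.2]{BKN18}.

\begin{enumerate}[label=(P\arabic*)]
\item\label{P:rsw} \emph{Russo--Seymour--Welsh bounds.} At $p=1/2$, a large rectangle of fixed aspect ratio has an open path joining its short sides with probability bounded away from $0$. In particular, for $p\ge1/2$ and $a\ge10$, the annulus $A(a,2a)$ has a $p$-open circuit with probability at least $c$.
\item\label{P:arm} \emph{One-arm estimates.} We have $\pi(r)=r^{-5/48+o(1)}$ as $r\to\infty$~\cite{LSW02}. For $r\ge1$ and $b\ge2a\ge4$,
\[
\pi(r)\le C\pi(2r),\qquad \pi(a,b)\le C\,\frac{\pi(b)}{\pi(a)},\qquad \sum_{y\in B(r)}\pi(|y|)\le Cr^2\pi(r).
\]
The last bound implies that $s^2\pi(s)\le Cr^2\pi(r)$ for $1\le s\le r$.
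\item\label{P:length} \emph{The correlation length.} There is a function $L\ge1$ on $[1/2,1)$, with $L(1/2)=\infty$ and $L(p)=(p-1/2)^{-4/3+o(1)}$ as $p\downarrow1/2$, such that $\pi_p(a,b)\le C\pi(a,b)$ whenever $b\le L(p)$~\cite{Kes87,SW01}.
\item\label{P:exp} \emph{Exponential decay.} For $p>1/2$, let $\cF(p,r)$ be the event that $A(0,r)$ has a $p$-open circuit that lies in an infinite $p$-open cluster. Then $\p(\cF(p,r)^c)\le Ce^{-cr/L(p)}$. This follows from~\cite[Lemma~39]{Nol08} by gluing rectangle crossings at the scales $2^jr$.
\end{enumerate}

We next record two simple properties of the invasion. Let $\ol I_n:=I_n\cup\partial I_n$ be the set of vertices examined by time $n$.

\begin{lemma}\label{lem:sampling}
Fix a ball $B=B(v,r)$ with $r\ge1$ and an interval $\Delta\subseteq[0,1]$ of length $|\Delta|$. With probability at least $1-2\exp(-cr^{1/5})$, simultaneously for all $1\le n\le\infty$,
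\[
\Big|\#\left\{x\in\ol I_n\cap B:U_x\in\Delta\right\}-|\Delta|\cdot|\ol I_n\cap B|\Big|\le r^{11/10}.
\]
\end{lemma}

\begin{proof}
List the vertices of $\ol I_\infty$ as $y_1=0,y_2,\dots$ in the order in which they enter the sets $\ol I_n$, breaking ties in a fixed way. The set $\ol I_{n+1}$ is determined by the weights on $\ol I_n$. Hence $y_j$ is determined by $U_{y_1},\dots,U_{y_{j-1}}$, and given these weights, $U_{y_j}$ is uniform. Take the weights of those $y_j$ that lie in $B$, in order, and append independent uniform variables until there are $|B|\le Cr^2$ terms. The resulting sequence is i.i.d., and for each $n$ the weights on $\ol I_n\cap B$ form an initial segment of it. The claim follows from the maximal form of Hoeffding's inequality.
\end{proof}

\begin{lemma}\label{lem:trap}
On $\cF(p,r)$, the vertex $x_j$ is $p$-open for every $j>|B(r)|$, and $I_\infty\setminus B(r)$ is contained in an infinite $p$-open cluster.
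\end{lemma}

\begin{proof}
Let $\Gamma$ be a circuit as in the definition of $\cF(p,r)$. The invasion reaches $\Gamma$ by time $|B(r)|$. From then on its boundary always contains a vertex of the infinite $p$-open cluster of $\Gamma$, so it accepts only $p$-open vertices. An invaded vertex outside $\Gamma$ is joined to $\Gamma$ through invaded vertices outside $\Gamma$. All of these were invaded after $\Gamma$ was reached, so they are $p$-open.
\end{proof}

Finally, we state the three estimates that are proved in Section~\ref{sec:remaining}. The first two are standard. Let $V_p(v,r)$ be the number of vertices of $B(v,r)$ that are joined to the complement of $B(v,3r)$ by a $p$-open path.

\begin{lemma}\label{lem:moments}
For $p\ge1/2$, $r\ge2$, and $k\ge1$, we have $\E\left[V_p(v,r)^k\right]\le k!\left(Cr^2\pi(r\wedge L(p))\right)^k$. Consequently, for all $\lambda>0$,
\[
\p\left(V_p(v,r)\ge\lambda r^2\pi(r\wedge L(p))\right)\le2e^{-c\lambda}.
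\]
\end{lemma}

\begin{lemma}\label{lem:annulus}
There are $c_0,u_0>0$ such that the following event $\cG(z,u)$ has probability at least $c_0$ for all $u\ge u_0$: the annulus $A(z;u,2u)$ contains a connected set of open vertices that includes a circuit of the annulus and at least $c_0u^2\pi(u)$ vertices whose first coordinate exceeds that of $z$.
\end{lemma}

\begin{lemma}\label{lem:heavy}
There is $c_1>0$ such that the following holds for $u_0\le s\le a\le b/8$. With probability at least $1-\pi(2a,b/2)-C(s/a)^{c_1}$, the annulus $A(a,b)$ contains a connected set of at least $cs^2\pi(s)$ open vertices that includes a circuit of the annulus.
\end{lemma}

\subsection{No alarms far from the source} \label{sec:far}

\begin{lemma}\label{lem:far}
If $v\ne0$ and $|v|^{\delta/30}\le r\le|v|^{1-6\delta}$, then the probability that $v$ ever raises an alarm at radius $r$ is at most $C\exp(-|v|^c)$.
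\end{lemma}

\begin{proof}
We may assume that $R:=|v|$ is large. Let $p:=1/2+R^{-3/4+\delta}$. By~\ref{P:length} we have $L(p)=R^{1-4\delta/3+o(1)}$, so $r+1\le L(p)\le R^{1-\delta}$. By~\ref{P:exp} and Lemmas~\ref{lem:moments} and~\ref{lem:sampling}, the following all hold outside an event of probability $C\exp(-R^c)$:
\begin{itemize}
\item the event $\cF(p,R/2)$;
\item the bound $7V_p(v,r+1)\le r^{91/48+\delta}$;
\item the conclusion of Lemma~\ref{lem:sampling} for the ball $B(v,r)$ and the interval $[0,p]$.
\end{itemize}
Assume this, fix $n$, and let $N:=|\ol I_n\cap B(v,r)|$. By Lemma~\ref{lem:trap}, every invaded vertex of $B(v,r+1)$ lies in an infinite $p$-open cluster. Each vertex has six neighbors, so $N\le7V_p(v,r+1)\le r^{91/48+\delta}$. The invaded vertices of $B(v,r)$ are $p$-open, so there are at most $pN+r^{11/10}$ of them. Therefore
\[
S_n(v,r)=2|I_n\cap B(v,r)|-N\le2R^{-3/4+\delta}r^{91/48+\delta}+2r^{11/10}.
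\]
Since $R\ge r^{1+6\delta}$ and $(3/4-\delta)(1+6\delta)\ge3/4+3\delta$, the right side is at most $2r^{55/48-2\delta}+2r^{11/10}$. For large $r$ this is smaller than $r^{55/48-\delta}$.
\end{proof}

\subsection{Alarms at the source} \label{sec:near}

The next lemma is responsible for the exponent in Theorem~\ref{thm:point}.

\begin{lemma}\label{lem:near}
For all large enough $t$, with probability at least $1-t^{-5/48+\delta}$ there is an integer $r\in[(2t)^\delta,t]$ such that $S_\infty(0,r)\ge r^{55/48-\delta}$.
\end{lemma}

\begin{proof}
Let $\gamma:=\delta^2/10$ and fix an integer $M$ with $1/M\le\min\{1,c_1\}\gamma/4$. Set
\[
a_i:=t^{i/M},\qquad A_i:=A(a_{i-1},a_i),\qquad p_i:=\tfrac12+a_i^{-3/4}t^{-\gamma}.
\]
For integers $\delta M+1\le i\le M$, define two events.
\begin{itemize}
\item $\cA_i$: the annulus $A_i$ contains a connected set of at least $a_i^{91/48}t^{-\gamma}$ open vertices that includes a circuit of $A_i$.
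\item $\cB_i$: the annulus $A_i$ has a $p_i$-closed circuit.
\end{itemize}
Let $\cI$ be the set of integers $i$ with $\delta M+2\le i\le M-1$, so that $|\cI|\ge(1-\delta)M-3$. The $o(1)$ terms below refer to $t\to\infty$. The proof has three steps.

\textbf{Step 1:} \emph{Each failure costs a one-arm probability.}

By~\ref{P:length} we have $L(p_i)=a_it^{4\gamma/3+o(1)}\ge a_i$. Duality, \ref{P:length}, and~\ref{P:arm} then give
\begin{equation}\label{eq:Bi}
\p(\cB_i^c)=\pi_{p_i}(a_{i-1},a_i)\le t^{-5/(48M)+o(1)}.
\end{equation}
Next, apply Lemma~\ref{lem:heavy} to $A_i$ with $s=a_{i-1}t^{-\gamma/4}$. We have $s\ge a_it^{-\gamma/2}$ and $91/96<1$, so $cs^2\pi(s)\ge a_i^{91/48}t^{-\gamma}$ for large $t$. By the choice of $M$,
\begin{equation}\label{eq:Ai}
\p(\cA_i^c)\le\pi(2a_{i-1},a_i/2)+Ct^{-c_1\gamma/4}\le t^{-5/(48M)+o(1)}.
\end{equation}

\textbf{Step 2:} \emph{Some open circuit is followed by a closed circuit.}

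The event $\bigcap_{i\in\cI}(\cA_{i-1}^c\cup\cB_i^c)$ is a union of at most $2^M$ events. Each of these is an intersection of $|\cI|$ distinct events of the form $\cA_j^c$ or $\cB_j^c$. Events with different indices $j$ depend on disjoint annuli. If $\cA_j^c$ and $\cB_j^c$ both appear, then $\p(\cA_j^c\cap\cB_j^c)\le\p(\cA_j^c)\p(\cB_j^c)$ by the Harris inequality, because the first event is increasing in the weights and the second is decreasing. By~\eqref{eq:Bi} and~\eqref{eq:Ai}, for large $t$,
\begin{equation}\label{eq:nopair}
\p\left(\cA_{i-1}\cap\cB_i\text{ fails for every }i\in\cI\right)\le2^Mt^{-\frac{5}{48}\left(1-\delta-\frac3M\right)+o(1)}\le t^{-5/48+\delta/2}.
\end{equation}

\textbf{Step 3:} \emph{Such a pair of circuits leaves a large surplus.}

For $i\in\cI$ let $r_i:=\lceil a_i\rceil$, which lies in $[(2t)^\delta,t]$ for large $t$. Outside an event of probability $C\exp(-t^c)$, the conclusion of Lemma~\ref{lem:sampling} holds for each ball $B(r_i)$ with both of the intervals $[0,1/2]$ and $(1/2,p_i]$. Assume this, assume that $\cA_{i-1}\cap\cB_i$ holds for some $i\in\cI$, and write $r=r_i$.

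Let $\Gamma$ be a $p_i$-closed circuit of $A_i$, and let $x_{\tau+1}$ be the first vertex of $\Gamma$ to be invaded. The set $I_\tau$ lies strictly inside $\Gamma$, so $\ol I_\tau\subseteq B(r)$. Since $x_{\tau+1}$ has the smallest weight in $\partial I_\tau$, \emph{all of $\partial I_\tau$ is $p_i$-closed}. The set $I_\tau$ meets the open circuit given by $\cA_{i-1}$, because $x_{\tau+1}$ lies outside that circuit. As $\partial I_\tau$ is closed, $I_\tau$ contains the whole open cluster of that circuit. Hence
\begin{equation}\label{eq:tau_large}
|\ol I_\tau|\ge a_{i-1}^{91/48}t^{-\gamma}\ge a_i^{91/48}t^{-2\gamma}.
\end{equation}

We now find two disjoint sets of invaded vertices in $B(r)$. First, every vertex of $\ol I_\tau$ with weight in $(1/2,p_i]$ is invaded, since it cannot lie in $\partial I_\tau$. Second, almost surely every open vertex of $\ol I_\infty$ is invaded. Indeed, otherwise all but finitely many invaded vertices would be open, and there is no infinite open cluster at $p=1/2$. With $N:=|\ol I_\infty\cap B(r)|$, we obtain
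\[
|I_\infty\cap B(r)|\ge\left(p_i-\tfrac12\right)|\ol I_\tau|+\tfrac12N-2r^{11/10}.
\]
Together with~\eqref{eq:tau_large}, this gives
\[
S_\infty(0,r)=2|I_\infty\cap B(r)|-N\ge2a_i^{55/48}t^{-3\gamma}-4r^{11/10}.
\]
Since $a_i\ge t^\delta$, we have $t^{3\gamma}\le a_i^{3\delta/10}$. So the right side exceeds $r^{55/48-\delta}$ for large $t$, and the lemma follows from~\eqref{eq:nopair}.
\end{proof}

To pass from time $\infty$ to time $n$, we show that the invasion stops changing near the source.

\begin{lemma}\label{lem:freeze}
With probability going to $1$ as $n\to\infty$, we have $S_n(0,r)=S_\infty(0,r)$ for all $r\le t_n$.
\end{lemma}

\begin{proof}
Write $t=t_n$ and let $p:=1/2+t^{-3}$, so that $L(p)=t^{4+o(1)}$. By~\ref{P:arm}--\ref{P:exp}, with probability going to $1$ there is an open circuit $\Gamma$ of $A(2t,t^2)$, there is a $p$-closed circuit of $A(t^2,t^3)$, and $\cF(p,t^5)$ holds. Assume this.

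The invasion must accept a vertex of the $p$-closed circuit. By Lemma~\ref{lem:trap} there is a last $p$-closed vertex $x_{\tau+1}$ that it accepts, and $\tau\le|B(t^5)|<n$ for large $n$. All of $\partial I_\tau$ is $p$-closed and $I_\tau$ meets $\Gamma$, so $\Gamma\subseteq I_\tau$. The vertices $x_j$ with $j\ge\tau+2$ are $p$-open, so they are not adjacent to $I_\tau$. Thus $\{x_j:j>\tau\}$ is an infinite connected set that is disjoint from $\Gamma$, and it must lie outside $\Gamma$. It follows that $I_n\cap B(2t)=I_\infty\cap B(2t)$, which proves the claim.
\end{proof}

\subsection{Putting everything together: proof of Theorem~\ref{thm:point}} \label{sec:together}

\begin{proof}[Proof of Theorem~\ref{thm:point}]
We may assume that $R$ is large. Let $\rho:=\lfloor R^{1-6\delta}\rfloor$. Suppose that the event of Lemma~\ref{lem:freeze} holds, and that the event of Lemma~\ref{lem:near} holds for $t=2^j\rho$ for every $j\ge0$. Each integer $t'\in[\rho,t_n]$ lies in $[t,2t]$ for one such $t$, and then $[(2t)^\delta,t]\subseteq[(t')^\delta,t']$. So $\rho_n(0)\le\rho$. By a union bound,
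\begin{equation}\label{eq:rank}
\limsup_{n\to\infty}\p\left(\rho_n(0)>\rho\right)\le\sum_{j\ge0}(2^j\rho)^{-5/48+\delta}\le CR^{-5/48+2\delta}.
\end{equation}

Now let $n$ be so large that $t_n\ge\rho$. Suppose that $\rho_n(0)\le\rho$ and that $v:=\wh v_n$ satisfies $|v|>R$. Then $\rho_n(v)\le\rho$ as well. The integer $t:=\lfloor\min\{|v|^{1-6\delta},t_n\}\rfloor$ lies in $[\rho,t_n]$, so $v$ raises an alarm at some radius $r\in[t^\delta,t]$. Since $|v|\le n$, we have $t\ge|v|^{1/20}/2$, and hence $|v|^{\delta/30}\le r\le|v|^{1-6\delta}$. By Lemma~\ref{lem:far} and a union bound over $v$ and $r$,
\[
\p\left(\rho_n(0)\le\rho,\ |\wh v_n|>R\right)\le\sum_{v:|v|>R}C|v|\exp(-|v|^c)\le\frac CR.
\]
Combined with~\eqref{eq:rank}, this proves the theorem.
\end{proof}

\subsection{Proofs of remaining lemmas} \label{sec:remaining}

The first proof is the usual induction on the number of points; compare~\cite{Kes86,Ngu88} and~\cite[Lemma~3.1]{DSV09}.

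\begin{proof}[Proof of Lemma~\ref{lem:moments}]
Take $v=0$. For $y\in B(r)$, let $\cE_y$ be the event that $y$ is counted by $V:=V_p(0,r)$. Fix $y_1,\dots,y_k,y\in B(r)$, and let $\cE:=\bigcap_i\cE_{y_i}$ and $u:=\min_i|y-y_i|\le2r$. We claim that
\begin{equation}\label{eq:addpoint}
\p(\cE\cap\cE_y)\le C\pi_p(u/4)\,\p(\cE).
\end{equation}
This is clear if $u<40$. Otherwise, by~\ref{P:rsw} and the Harris inequality, requiring a $p$-open circuit of $A(y;u/4,u/2)$ lowers the left side by at most a constant factor. When there is such a circuit, the paths from $y_1,\dots,y_k$ can be rerouted along it so as to avoid $B(y,u/4)$. Also, $\cE_y$ yields a $p$-open crossing of $A(y;0,u/4)$. These two events depend on disjoint sets of weights, which proves~\eqref{eq:addpoint}.

Let $\Sigma:=\sum_{y\in B(2r)}\pi_p(|y|/4)$. Then $\E[V]\le\Sigma$, and summing~\eqref{eq:addpoint} gives $\E[V^{k+1}]\le Ck\Sigma\,\E[V^k]$. By monotonicity, \ref{P:length}, and~\ref{P:arm}, we have $\pi_p(|y|/4)\le C\pi(|y|)+C\pi(r\wedge L(p))$, so $\Sigma\le Cr^2\pi(r\wedge L(p))$. This proves the moment bound. The tail bound follows by summing the exponential series and applying Markov's inequality.
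\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:annulus}]
Let $w$ be a vertex nearest to $z+(3u/2,0)$, let $r:=u/20$, and let $V:=V_{1/2}(w,r)$. For large $u$, the ball $B(w,2r)$ lies in $A(z;u,2u)$ and to the right of $z$. By~\ref{P:arm} we have $\E[V]\ge cu^2\pi(u)$, and by Lemma~\ref{lem:moments} we have $\E[V^2]\le C(u^2\pi(u))^2$. The Paley--Zygmund inequality shows that $V\ge cu^2\pi(u)$ with probability at least $c$.

By~\ref{P:rsw}, with probability at least $c$ there is an open circuit of $A(w;r,2r)$ that is joined, by an open path in $A(z;u,2u)$, to an open circuit of $A(z;u,2u)$. By the Harris inequality, the two events occur together with probability at least $c$. When they do, every vertex counted by $V$ is joined to the first circuit by an open path in $B(w,2r)$, which gives the required set.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:heavy}]
By duality and symmetry, $A(2a,b/2)$ has an open circuit with probability $1-\pi(2a,b/2)$. Condition on the innermost such circuit $\Gamma$. This reveals nothing about the weights outside $\Gamma$. Resample the weights on and inside $\Gamma$ to obtain an auxiliary configuration, which is i.i.d.\ given $\Gamma$ and agrees with the original one outside $\Gamma$.

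Let $z$ be a vertex of $\Gamma$ with the largest first coordinate, and note that $B(z,a)\subseteq A(a,b)$. In the auxiliary configuration, consider the events $\cG(z,2^js)$ for $j\ge0$ with $2^{j+1}s\le a$. They are independent, and there are at least $\log_2(a/s)-1$ of them. By Lemma~\ref{lem:annulus}, one of them occurs with probability at least $1-C(s/a)^{c_1}$.

Suppose that $\cG(z,u)$ is such an event. Its circuit lies in $B(z,a)$ and surrounds $z$, while $\Gamma$ passes through $z$ and leaves $B(z,a)$. So the two circuits share a vertex. Hence at least $c_0u^2\pi(u)\ge cs^2\pi(s)$ vertices to the right of $z$ are joined to $\Gamma$ by paths in $B(z,a)$ that are open in the auxiliary configuration. These vertices lie outside $\Gamma$. Stopped at their first visit to $\Gamma$, the paths are therefore open in the original configuration. Together with $\Gamma$ they form the required set.
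\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The optimal number of guesses in the plane} \label{sec:set}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

In this section we prove Theorem~\ref{thm:set}. We need a lower bound that applies to every rule, and a volume estimate that converts distances into numbers of guesses. Let $\Cl(v)$ be the open cluster of $v$ at $p=1/2$, which is empty if $v$ is closed.

\begin{lemma}\label{lem:lower}
We have $\liminf_{n}\err_n(K)\ge\frac12\p(|\Cl(0)|\ge2K)\ge K^{-5/91-o(1)}$ as $K\to\infty$.
\end{lemma}

\begin{proof}
Let $I_n^u$ be the invasion started from $u$, built from the same weights. If $u$ is open, this invasion fills $\Cl(u)$ before it accepts any other vertex. Hence $I_n^u=I_n^v$ whenever $v\in\Cl(u)$ and $|\Cl(u)|\le n$.

Fix a rule $H$ with $K$ guesses and let $q(u,A):=\p(u\in H(A))$, so that $\sum_uq(u,A)\le K$. Let $\cE(u):=\{2K\le|\Cl(u)|\le n\}$ and define
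\[
f(u,v):=\E\left[\frac{q(u,I_n^u)}{|\Cl(u)|}\,;\ \cE(u),\ v\in\Cl(u)\right].
\]
By translation invariance, $\sum_vf(0,v)=\sum_uf(u,0)$. That is,
\[
\p\left(0\in H(I_n),\ \cE(0)\right)=\E\Bigg[\frac{1}{|\Cl(0)|}\sum_{u\in\Cl(0)}q(u,I_n)\,;\ \cE(0)\Bigg]\le\frac12\p(\cE(0)).
\]
So $\err_n(K)\ge\frac12\p(\cE(0))$. Since $\Cl(0)$ is almost surely finite, the first inequality follows.

For the second, suppose that $0$ is open, that $A(0,2u)$ has an open crossing, and that $\cG(0,u)$ holds. The crossing meets the circuit, so $|\Cl(0)|\ge c_0u^2\pi(u)$. By the Harris inequality this has probability at least $c\pi(2u)$. It remains to choose $u=K^{48/91+o(1)}$ with $c_0u^2\pi(u)\ge2K$.
\end{proof}

The next lemma is a version of the volume bounds of~\cite{Zha95,Jar03}.

\begin{lemma}\label{lem:volume}
For $R\ge1$ we have $\p\left(|I_\infty\cap B(R)|>R^{91/48+\delta}\right)\le C\exp(-R^c)$.
\end{lemma}

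\begin{proof}
We may assume that $R$ is large. The ball $B(\sqrt R)$ has at most $CR$ vertices. The rest of $B(R)$ is covered by $O(\log R)$ annuli $A(s,2s)$ with $\sqrt R\le s\le R$. For such an $s$, let $p:=1/2+s^{-3/4+\delta}$. Then $L(p)=s^{1-4\delta/3+o(1)}$ and $s^2\pi(L(p))=s^{91/48+5\delta/36+o(1)}$. By~\ref{P:exp} and Lemmas~\ref{lem:trap} and~\ref{lem:moments},
\[
|I_\infty\cap A(s,2s)|\le V_p(0,2s)\le s^{91/48+\delta/2}
\]
outside an event of probability $C\exp(-s^c)$. Summing over the annuli proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:set}]
Given any estimator $\wh v_n$, consider the rule that returns the $K$ vertices of $I_n$ nearest to $\wh v_n$, with ties broken uniformly at random. If $|\wh v_n|\le R$, then every vertex that is at least as near to $\wh v_n$ as the source lies in $B(2R)$. So by Lemma~\ref{lem:volume},
\begin{equation}\label{eq:convert}
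\err_n(K)\le\p(|\wh v_n|>R)+C\exp(-R^c)\qquad\text{whenever }K\ge(2R)^{91/48+\delta}.
\end{equation}
Taking $2R=K^{1/(91/48+\delta)}$ and the estimator of Theorem~\ref{thm:point}, we get
\[
\limsup_{n\to\infty}\err_n(K)\le CK^{-(5/48-2\delta)/(91/48+\delta)}.
\]
As $\delta$ is arbitrary, this matches Lemma~\ref{lem:lower} and proves the claims about $\err_n(K)$ and $K(\eps)$. Finally, apply~\eqref{eq:convert} to an arbitrary estimator with $K=\lceil(2R)^{91/48+\delta}\rceil$. By Lemma~\ref{lem:lower}, $\liminf_n\p(|\wh v_n|>R)\ge R^{-5/48-\delta}$ for all large $R$, which proves the last claim.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The source cannot be found on regular trees} \label{sec:tree}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We now prove Theorem~\ref{thm:tree}. Let $\sigma:=d-1\ge2$ and $p_c:=1/\sigma$; constants in this section depend only on $\sigma$. We recall the structure of the invasion in Section~\ref{sec:tree_prelim}, compare it with critical percolation in Section~\ref{sec:tree_lr}, and conclude in Section~\ref{sec:tree_together}.

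\subsection{Preliminaries} \label{sec:tree_prelim}

The following decomposition is that of~\cite{AGHS08}, and we derive it in the form that we need. Root the tree at $\src$. For a vertex $x$, let $W(x)$ be the infimum, over infinite descending paths from $x$, of the supremum of the weights on the path, not counting $U_x$. With $Y(x):=\max\{U_x,W(x)\}$, the value $W(x)$ is the minimum of $Y$ over the children of $x$.

Let $\theta(w)$ be the survival probability of a branching process with $\mathrm{Binomial}(\sigma,w)$ offspring. For $x\ne\src$ we have $\p(W(x)\le w)=\theta(w)$ and $\p(Y(x)>w)=\zeta(w):=1-w\theta(w)$, so
\begin{equation}\label{eq:fixed}
1-\theta(w)=\zeta(w)^\sigma.
\end{equation}
On $(p_c,1)$ the density of $Y(x)$ is $\theta(w)+w\theta'(w)$. The two terms correspond to $U_x=w>W(x)$ and to $U_x<w=W(x)$. By differentiating~\eqref{eq:fixed}, we see that given $Y(x)=w$ the second case has probability
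\[
m(w):=\frac{w\theta'(w)}{\theta(w)+w\theta'(w)}=\sigma w\zeta(w)^{\sigma-1}.
\]

Define the \emph{backbone} $z_0=\src,z_1,\dots$ by letting $z_{i+1}$ be the child of $z_i$ that minimizes $Y$, and set $W_i:=W(z_i)$. The \emph{bush} $D_i$ consists of $z_i$ together with the descending $W_i$-open clusters of its children other than $z_{i+1}$. Given $W_i=w$, the child $z_{i+1}$ is uniform and the branches at the children are independent. The branch at $z_{i+1}$ is conditioned on $Y=w$. Each other branch is conditioned on $Y>w$, that is, on its $w$-open cluster being finite. Iterating this observation gives two facts.

\begin{enumerate}[label=(T\arabic*)]
\item\label{T:chain} The sequence $(W_i)$ is a Markov chain. From $w$ it stays put with probability $m(w)$. Otherwise it jumps down to a value with distribution function $\theta(\cdot)/\theta(w)$.
\item\label{T:bush} The backbone is a uniform ray, independent of $(W_i)$. Given both, the bushes are independent, and $D_i$ is a percolation cluster with parameter $W_i$ conditioned to be finite.
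\end{enumerate}

Let $w_1>w_2>\cdots$ be the successive values of the chain, let $\ell_j$ be the time that it spends at $w_j$, and let $\lambda_j:=\ell_1+\dots+\ell_j$, with $\lambda_0:=0$. The $j$th \emph{pond} is $P_j:=\bigcup_{\lambda_{j-1}\le i<\lambda_j}D_i$, and its \emph{outlet} is $y_j:=z_{\lambda_j}$. Write $s_j:=|P_j|$ and $J_k:=P_1\cup\dots\cup P_k$.

All weights in $P_j$, apart from that of its first vertex, are below $w_j$. The outlet $y_j$ has weight $w_j$, and every other vertex of $\partial J_j$ has a larger weight. Since also $W(y_j)<w_j$, we obtain a third fact.

\begin{enumerate}[label=(T\arabic*),start=3]
\item\label{T:future} The invasion first fills $J_k$, then accepts $y_k$, and from then on is the invasion of the subtree of $y_k$ started at $y_k$. Given
\[
X_k:=\left((w_j,\ell_j)_{j\le k},\ y_k,\ J_k\right),
\]
the weights of the strict descendants of $y_k$ are i.i.d.\ uniform variables conditioned on $W(y_k)<w_k$.
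\end{enumerate}

\subsection{Comparison with critical percolation} \label{sec:tree_lr}

Let $\Q$ be the law for $X_k$ under which $(w_j,\ell_j)_{j\le k}$ and $y_k$ have the same joint law as under $\p$, while the bushes are independent percolation clusters with parameter $p_c$. Let $Z_k$ be the likelihood ratio of $\p$ with respect to $\Q$, evaluated at $X_k$. Define
\[
g(w):=w(1-w)^{\sigma-1},\qquad h(w):=g(w)/g(p_c).
\]
The function $g$ has a nondegenerate maximum at $p_c$.

For $i\ge1$, a possible value of $D_i$ with $b$ vertices requires $b-1$ open and $(\sigma-1)b$ closed vertices. Given $W_i=w$, its probability under $\p$ is therefore
\begin{equation}\label{eq:bush}
\frac{w^{b-1}(1-w)^{(\sigma-1)b}}{\zeta(w)^{\sigma-1}}=\frac{\sigma g(w)^b}{m(w)},
\end{equation}
while under $\Q$ it is $\sigma g(p_c)^b$. For $i=0$ there is one more child, and the ratio of the two probabilities gains the factor $(1-w)/((1-p_c)\zeta(w))\le2$. Hence
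\begin{equation}\label{eq:LR}
Z_k\le2\prod_{j=1}^kh(w_j)^{s_j}m(w_j)^{-\ell_j}.
\end{equation}

\begin{definition}[The event $\cN$]
For $\eta\in(0,1/2)$ and $k\ge1$, let $\cN$ be the event that
\[
1-m(w_k)\le e^{-(1-\eta)k},\qquad\lambda_k\ge e^{(1-\eta)k},\qquad|J_k|\le e^{(2+\eta)k},\qquad Z_k\le e^{(1/2+\eta)k}.
\]
\end{definition}

\begin{lemma}\label{lem:nice}
For each fixed $\eta$, we have $\p(\cN)\to1$ as $k\to\infty$.
\end{lemma}

\begin{proof}
By~\ref{T:chain}, the ratios $\theta(w_{j+1})/\theta(w_j)$ are i.i.d.\ and uniform on $[0,1]$, so $\theta(w_j)=e^{-j+o(j)}$ almost surely. Expanding~\eqref{eq:fixed} as $w\downarrow p_c$ gives $\sigma w-1=\binom\sigma2w^2\theta(w)+O(\theta(w)^2)$, and then $1-m(w)\sim\sigma w-1$. Also, $\log(1/h(w))$ is of order $(w-p_c)^2$. With $\alpha_j:=\log(1/m(w_j))$ and $\beta_j:=\log(1/h(w_j))$, it follows that almost surely
\begin{equation}\label{eq:levels}
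\alpha_j\sim1-m(w_j)=e^{-j+o(j)},\qquad\beta_j=e^{-2j+o(j)}.
\end{equation}
This gives the first condition in $\cN$. For the others, condition on a sequence $(w_j)_{j\ge1}$ that satisfies~\eqref{eq:levels}. The pairs $(\ell_j,s_j)$ are then independent, and $\ell_j$ is geometric with success probability $1-m(w_j)$. Since $\lambda_k\ge\ell_k$, the second condition holds with probability going to $1$. We also see that the first two moments of $\alpha_j\ell_j$ tend to $1$ and $2$.

Next we find the law of $s_j$ for $j\ge2$. Write $m=m(w_j)$. Consider a possible value of $(P_j,y_j)$ in which the pond has $s$ vertices and the outlet is at distance $\ell$ from $y_{j-1}$. By~\ref{T:chain}, \ref{T:bush}, and~\eqref{eq:bush}, its probability given $y_{j-1}$ is
\[
m^{\ell-1}(1-m)\cdot\sigma^{-\ell}\cdot\left(\frac\sigma m\right)^{\ell}g(w_j)^s=\frac{1-m}{m}\,g(w_j)^s.
\]
The rooted $\sigma$-ary tree has $\frac{1}{(\sigma-1)s+1}\binom{\sigma s}{s}$ subtrees with $s$ vertices that contain its root, and each has $(\sigma-1)s+1$ possible outlets. So the probability that $s_j=s$ is proportional to $\binom{\sigma s}{s}g(p_c)^se^{-\beta_js}$. By Stirling's formula, $\binom{\sigma s}{s}g(p_c)^s\sim cs^{-1/2}$. For $a\in\{0,1,2\}$ we have $\sum_{s\ge1}s^{a-1/2}e^{-\beta s}\sim\Gamma(a+1/2)\beta^{-a-1/2}$ as $\beta\downarrow0$. Hence the first two moments of $\beta_js_j$ tend to $1/2$ and $3/4$.

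The first pond is finite and does not depend on $k$, so it can be ignored. By~\eqref{eq:levels}, the conditional mean of $s_2+\dots+s_k$ is $e^{2k+o(k)}$, and Markov's inequality gives the third condition. By Chebyshev's inequality,
\[
\frac1k\sum_{j=1}^k(\alpha_j\ell_j-\beta_js_j)\to1-\frac12=\frac12
\]
in probability. In view of~\eqref{eq:LR}, this gives the fourth condition.
\end{proof}

\subsection{Putting everything together: proof of Theorem~\ref{thm:tree}} \label{sec:tree_together}

\begin{proof}[Proof of Theorem~\ref{thm:tree}]
Let $H$ be a rule with $K$ guesses. Fix a small $\eta>0$, and set
\[
k:=\left\lfloor\frac{\log n}{2+2\eta}\right\rfloor,\qquad\Lambda:=e^{(1-\eta)k}.
\]
On $\cN$ we then have $|J_k|<n$.

Let $J$ be a finite connected set with $|J|<n$, let $y\in\partial J$, and let $w\in(p_c,1)$. Run the invasion from $y$ in the branch at $y$ that points away from $J$, with the weights in this branch conditioned on $W(y)<w$. Let $I'$ consist of its first $n-|J|$ vertices, and define
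\[
F_w(v,y,J):=\p\left(v\in H(J\cup I')\right).
\]
Set $F_w:=0$ when $|J|\ge n$. The function $F_w$ is invariant under automorphisms of the tree, and $\sum_vF_w(v,y,J)\le K$. By~\ref{T:future} and the definition of $\cN$,
\begin{equation}\label{eq:change}
\p\left(\src\in H(I_n),\ \cN\right)\le e^{(1/2+\eta)k}\,\E_\Q\left[F_{w_k}(\src,y_k,J_k)\,;\ 1-m(w_k)\le\Lambda^{-1},\ \lambda_k\ge\Lambda\right].
\end{equation}

To bound the expectation, condition on $w_k=w$, where $1-m(w)\le\Lambda^{-1}$. Then $\ell_k$ is geometric and independent of $\lambda_{k-1}$, so $\lambda_k$ takes any given value with probability at most $\Lambda^{-1}$. Let $J$ be a finite connected set containing $\src$, let $y\in\partial J$, and let $\ell:=\dist(\src,y)$. Since $J$ contains $\ell$ vertices of the path from $\src$ to $y$, and $p_c=1/\sigma$,
\[
\Q\left(y_k=y,\ J_k=J\mid w_k=w\right)\le\frac1\Lambda\cdot\frac{p_c^{|J|-\ell}(1-p_c)^{|\partial J|-1}}{(\sigma+1)\sigma^{\ell-1}}\le\frac{\mu(J)}{\Lambda},
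\]
where $\mu(J):=p_c^{|J|}(1-p_c)^{|\partial J|-1}$. This bound does not depend on the position of the source in $J$. The conditional expectation is thus at most $\Lambda^{-1}\sum_y\Phi(\src,y)$, where
\[
\Phi(v,y):=\mathbf 1_{\{\dist(v,y)\ge\Lambda\}}\sum_{J:\ v\in J,\ y\in\partial J}\mu(J)F_w(v,y,J).
\]

The function $\Phi$ is invariant under automorphisms, so it depends only on $\dist(v,y)$. We may therefore fix $y$ and sum over $v$ instead. Summing over $v$ first, we obtain at most $K\sum_J\mu(J)$, where $J$ ranges over the finite connected sets that have $y\in\partial J$ and reach distance $\Lambda$ from $y$. Now $\mu(J)$ is the probability that $J$ is an open cluster of critical percolation on the tree with $y$ removed. So $\sum_J\mu(J)$ is the expected number of neighbors of $y$ whose cluster reaches distance $\Lambda$ from $y$. This is at most $C/\Lambda$, by Kolmogorov's estimate for the survival of a critical branching process. Hence the expectation in~\eqref{eq:change} is at most $CK\Lambda^{-2}$, and
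\[
\p\left(\src\in H(I_n)\right)\le\p(\cN^c)+CKe^{-(3/2-3\eta)k}\le\p(\cN^c)+CKn^{-\frac{3/2-3\eta}{2+2\eta}}.
\]
This bound is uniform in $H$. If $K\le n^{3/4-\delta}$ and $\eta$ is small enough in terms of $\delta$, it tends to $0$ by Lemma~\ref{lem:nice}.
\end{proof}

\end{document}
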